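# A Linear Independence Measure for 1 and Two Consecutive Zeta Values

Claude

*Autonomous unpublished manuscript*

*Abstract.* We estimate the denominators and the absolute values of certain Hankel determinants. As a consequence, we obtain effective power lower bounds for linear forms in $1,\zeta(2),\zeta(3)$ and in $1,\zeta(3),\zeta(4)$. In particular, $\zeta(3)/\pi^2$ and $\zeta(3)/\pi^4$ are not Liouville numbers.

## 1. Introduction

For $\ell\in\{1,2\}$ and integers $a_0,a_1,a_2$, not all zero, put
$$\Lambda=a_0+a_1\zeta(\ell+1)+a_2\zeta(\ell+2),\qquad H=\max(|a_0|,|a_1|,|a_2|).$$
We are concerned with bounding $|\Lambda|$ from below by a fixed power of $H$.

Such bounds are classical when $a_1a_2=0$. For $\zeta(3)$ the first one is due to R. Apéry [1]. G. Rhin and C. Viola [2] showed that the irrationality exponent of $\zeta(3)$ is less than $5.513891$, and the bound $4.613$ is announced in [3] (see also [4]).

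Much less is known for three terms. S. Dauguet and W. Zudilin [5] estimated forms in $1,\zeta(2),\zeta(3)$ under arithmetic restrictions on the coefficients, which are too strong to imply linear independence. In 2026 A. Fauzan [6] proved the irrationality of $\zeta(5)$, with a measure, by means of Hankel determinants (for earlier uses of determinants see [7], [8]). By this method Q. Tang proved that $\Lambda\ne0$ for $\ell=1$ (we quote [9] from [10]), and L. Lai [10] proved it for $\ell=2$. These two theorems are qualitative, and to our knowledge no power bound has been obtained for either triple. We show that
$$|a_0+a_1\zeta(2)+a_2\zeta(3)|>H^{-20},\qquad |a_0+a_1\zeta(3)+a_2\zeta(4)|>H^{-26}\tag{1}$$
whenever $H$ exceeds an effective constant.

For $\ell=2$ our determinants are Lai's with a different rational function, and the rank argument in Lemma 5 follows [10]. The nonvanishing proof in [10] uses an auxiliary prime larger than a coefficient of $\Lambda$, whereas (1) needs nonzero determinants of order about $\log H$. We obtain them from a difference equation, adapting the arguments of [11, Section 5] and [3, Section 2.5]. Small primes are treated with a lemma of S. A. Zlobin [12] on integer-valued polynomials.

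The determinants are constructed in Section 2. Theorem 1 in Section 3 bounds them from below, and Theorem 2 in Section 4 bounds them from above. The inequalities (1) are Theorem 3 in Section 5.

## 2. Hankel determinants

Until Section 5 we assume that $(a_1,a_2)\neq(0,0)$. All symbols $O$ and $o$ are effective and uniform in $a_0,a_1,a_2$. We write $x^+=\max(x,0)$.

Let $\mathcal F$ be the space of functions in $\mathbb Q(t)$ whose finite poles are negative integers. We write such a function as
$$F(t)=P(t)+\sum_{s,j\ge1}\frac{A_{s,j}}{(t+j)^s},\qquad P\in\mathbb Q[t],\tag{2}$$
and put $K_s(F)=\sum_jA_{s,j}$. Define
$$I(F)=\frac1{2\pi i}\int_{-1/2-i\infty}^{-1/2+i\infty}F(t)\frac{\pi^2\,dt}{\sin^2\pi t}.$$

**Lemma 1.** *For $F\in\mathcal F$ we have $I(F(t+1))-I(F(t))=F'(0)$. Moreover,*
$$I\big((t+j)^{-s}\big)=s\sum_{k\ge j}k^{-s-1},\qquad I(t^k)=B_k,\qquad I\left(\binom tk\right)=\frac{(-1)^k}{k+1},$$
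*where $\sum B_kx^k/k!=x/(e^x-1)$.*

**Proof.** The difference is the residue of the integrand at $t=0$. Applying this relation to $(t+k)^{-s}$ and summing over $k\ge j$, we get the first formula. The other two follow by applying it to $t^{k+1}$ and to $\binom t{k+1}$. ∎

Put $\alpha=(\ell+1)a_1$, $\beta=-a_2$ and $M(F)=I(\alpha F+\beta F')$. Then $M((t+j)^{-s})=\omega_s-T_s(j)$, where
$$\omega_s=\alpha s\,\zeta(s+1)-\beta s(s+1)\zeta(s+2),\qquad T_s(j)=\sum_{k=1}^{j-1}\left(\frac{\alpha s}{k^{s+1}}-\frac{\beta s(s+1)}{k^{s+2}}\right).$$
In particular, $\omega_\ell=\ell(\ell+1)(\Lambda-a_0)$. Let $\theta_\ell=-\ell(\ell+1)a_0$ and $\theta_s=0$ for $s\ne\ell$. For the function (2) define
$$L(F)=M(P)+\sum_{s,j}A_{s,j}\big(\theta_s-T_s(j)\big)=M(F)-\sum_s(\omega_s-\theta_s)K_s(F).\tag{3}$$
The values of $L$ are rational. The sums $K_s$ are invariant under translation, so Lemma 1 gives
$$L(F(t-1))=L(F(t))\quad\text{if $F$ has a zero of order at least 3 at $t=-1$.}\tag{4}$$

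We choose the following parameters.

| $\ell$ | $b_1,\dots,b_{\ell+3}$ | $c_1,\dots,c_{\ell+3}$ | $\rho$ | $\delta=\sum(c_i-b_i)$ |
|---|---|---|---|---|
| 1 | $-1,-1,0,20$ | $2,3,4,5$ | 12 | $-4$ |
| 2 | $-1,0,0,19,20$ | $2,3,4,5,6$ | 9 | $-18$ |

For a large integer $n$ put $r=\rho n$ and
$$\varepsilon(x)=\#\{i:b_i<x\}-\#\{i:c_i<x\},\qquad R(t)=\prod_{u\in\mathbb Z}(t+u)^{\varepsilon(u/n)}.$$
The function $R$ has degree $\delta n$ and has triple zeros at $-1,\dots,-2n$. Its poles are the points $-j$ with $5n<j\le20n$, and their orders are at most $\ell$. For a polynomial $Q$ write $\mathcal L(Q)=L(RQ)$, and let
$$\Delta_m=\det\big(\mathcal L(t^{i+j})\big)_{0\le i,j<m}\in\mathbb Q,\qquad\Delta_0=1.$$

**Lemma 2.** *There is an $m$ such that $r-4\le m\le r$ and $\Delta_m\ne0$.*

**Proof.** Let $m\le r$ be the largest index with $\Delta_m\neq0$, and suppose that $m\le r-5$. There is a monic polynomial $P$ of degree $m$ with $\mathcal L(Pt^k)=0$ for $k<m$.

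This equality holds for all $k<r$. Otherwise take the first $k$ for which it fails, and write the form $\mathcal L(Q_1Q_2)$ in the basis $1,\dots,t^{m-1},P,tP,\dots,t^{k-m}P$. Its matrix has two diagonal blocks, the second of which is antitriangular. Hence $\Delta_{k+1}=\pm\Delta_m\mathcal L(Pt^k)^{k-m+1}\ne0$, contrary to the choice of $m$.

Consider the formal series
$$S(X)=\mathcal L\left(\frac1{X-t}\right)=\sum_{k\ge0}\mathcal L(t^k)X^{-k-1}.$$
By what we have just proved, there is a polynomial $P_1$ such that $E=S-P_1/P=O(X^{-r-m-1})$.

Put $b(t)=\prod(t+b_in)$ and $c(t)=\prod(t+c_in)$. These polynomials have degree at most 5, and
$$c(t)R(t-1)=b(t)R(t).\tag{5}$$
By (4) and (5), $\mathcal L(c(t+1)Q(t))=\mathcal L(b(t)Q(t-1))$ for every polynomial $Q$. Applying this to the coefficients of the expansion of $1/(X-t)$, we find that $c(X+1)S(X)-b(X+1)S(X+1)$ is a polynomial. Therefore
$$P(X)P(X+1)\big(c(X+1)E(X)-b(X+1)E(X+1)\big)$$
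is a polynomial. It is also $O(X^{m-r+4})$, so it vanishes. By (5), the Laurent series $E/R$ is invariant under $X\mapsto X+1$, and hence is constant. Thus $S$ is a rational function.

If $Q_0$ is the denominator of $S$, then $\mathcal L(Q_0t^k)=0$ for all $k$. Multiplying $RQ_0$ by the denominator of $R$, we obtain a nonzero polynomial $G$ with $L(Gt^k)=0$ for all $k$. This means that the operator $G(d/dx)$ annihilates
$$\sum_{k\ge0}L(t^k)\frac{x^k}{k!}=\frac{(\alpha+\beta x)x}{e^x-1}.$$
But this function has poles, while the solutions of a linear differential equation with constant coefficients are entire. ∎

## 3. Denominators of the determinants

In this section $m\le r$. We consider three ranges of primes.

Let $D$ be the least common multiple of $1,2,\dots,20n$. Lemma 1 and the identity $\binom tk'=\sum_{i=1}^k\frac{(-1)^{i-1}}i\binom t{k-i}$ show that
$$D^2L\left(\binom tk\right)\in\mathbb Z\quad(k<20n).\tag{6}$$
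It is also clear that
$$D^{s+2}T_s(j)\in\mathbb Z\quad(j\le20n).\tag{7}$$

Call the function (2) *normal* if only $s\le\ell$ and $j\le20n$ occur in it, all the numbers $D^{\ell-s}A_{s,j}$ are integers, and $D^\ell P$ is integer-valued. By [12, Lemma 2], the product of a normal function and an integer-valued polynomial of degree at most $20n$ is normal.

**Lemma 3.** *If $p\le5\sqrt n$, then*
$$\operatorname{ord}_p\Delta_m\ge\frac{m(m+\delta n)}{p-1}-O(n\log n).$$

**Proof.** Consider the constant multiple of $R$ given by
$$R^*(t)=\prod_{i\le3}\frac{\prod_{b_in<u\le c_in}(t+u)}{((c_i-b_i)n)!}\cdot\prod_{i>3}\frac{((b_i-c_i)n-1)!}{\prod_{c_in<u\le b_in}(t+u)}.$$
Each of the $\ell$ factors with $i>3$ is an integer combination of fractions $1/(t+j)$, so their product is normal. The other three factors are integer-valued polynomials. Hence $F_{ij}=R^*\binom ti\binom tj$ is normal for $i,j<m$. Its polynomial part has degree less than $20n$, and (6) and (7) give $D^{\ell+2}L(F_{ij})\in\mathbb Z$. Now
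$$\Delta_m=(R/R^*)^m\prod_{i<m}i!^2\cdot\det\big(L(F_{ij})\big).$$
It remains to use $\operatorname{ord}_pk!=k/(p-1)+O(\log n)$ for $k\le20n$, and $\operatorname{ord}_pD=O(\log n)$. ∎

Now let $p>5\sqrt n$, so that $\operatorname{ord}_pD\le1$. For a residue $q$ modulo $p$ put
$$v_q=\sum_{u\equiv q}\varepsilon(u/n).$$
Suppose that $F=RQ$, where $Q\in\mathbb Z[t]$ is divisible by $(t+q)^k$. Then the coefficients in (2) satisfy
$$\operatorname{ord}_pA_{s,j}\ge v_q+k+s\qquad(j\equiv q).\tag{8}$$
Indeed, substitute $t=-j+pX$. A factor $t+u$ of $R$ with $u\not\equiv q$ becomes a unit of $\mathbb Z_p[[X]]$. A factor with $u\equiv q$ becomes $pX$ or $p$ times a unit, because $|u-j|<p^2$. Thus the Laurent coefficients of $F$ in $X$ lie in $p^{v_q+k}\mathbb Z_p$.

Put $\varphi(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part, and
$$W(x)=\sum_{i,j}\varphi\Big(\frac{b_i-c_j}x\Big)-\sum_{i<j}\varphi\Big(\frac{b_i-b_j}x\Big)-\sum_{i<j}\varphi\Big(\frac{c_i-c_j}x\Big).$$

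**Lemma 4.** *If $p>5\sqrt n$, then*
$$\operatorname{ord}_p\Delta_m\ge\frac{m(m+\delta n)}p-3m-\frac p4W\Big(\frac pn\Big).$$

**Proof.** First let $F=R\prod_q(t+q)^{k_q}$ with $k_q\ge0$, and put $w=\min_q(v_q+k_q)$. We claim that
$$\operatorname{ord}_pL(F)\ge w-2.\tag{9}$$
For any integer $q$, substitute $t=-q+pX$ in (2). The $p$-adic Gauss valuation of $F$ as a function of $X$ is at least $w$. By (8) the same holds for every partial fraction, and hence for $P$. So the values of $P$ at integers lie in $p^w\mathbb Z_p$, and so do its coefficients in the basis $\binom tk$. Now (9) follows from (3) and (6)–(8), provided that $\deg P<20n$. This condition holds for all functions used below.

Define monic polynomials $Q_i=\prod_q(t+q)^{k_q(i)}$ of degree $i$ as follows. Put $Q_0=1$ and $Q_{i+1}=(t+q)Q_i$, where $q$ attains the minimum $w_i=\min_q(v_q+2k_q(i))$. By (9),
$$\operatorname{ord}_p\mathcal L(Q_iQ_j)\ge\frac{w_i+w_j}2-2\qquad(i,j<m).$$
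We have $\Delta_m=\det(\mathcal L(Q_iQ_j))$. With $m_q=k_q(m)$ this gives
$$\operatorname{ord}_p\Delta_m\ge\sum_{i<m}(w_i-2)=\sum_qm_q(v_q+m_q-3).$$
Write $m_q=m/p+x_q$ and $v_q=\delta n/p+y_q$, so that $\sum x_q=\sum y_q=0$. The last sum equals
$$\frac{m(m+\delta n)}p-3m+\sum_qx_q(x_q+y_q),$$
and $x_q(x_q+y_q)\ge-y_q^2/4$.

Finally, let $\psi(x)=\{x\}-\frac12$. Comparing jumps and mean values, we see that
$$y_q=\sum_i\left(\psi\Big(\frac{u-c_in}p\Big)-\psi\Big(\frac{u-b_in}p\Big)\right)\qquad(q-1<u<q).$$
Since $\int_0^1\psi(x)\psi(x+a)\,dx=\frac1{12}-\frac12\varphi(a)$, we get $\sum y_q^2=pW(p/n)$. ∎

For $x\ge7$ and $2<y\le2+x$ put
$$v(y)=\sum_{k\in\mathbb Z}\varepsilon(y+kx),\qquad h(y)=-\sum_{k\ge1}\varepsilon(y+kx).$$
For $\lambda\ge0$ define
$$\Phi_\lambda(x)=\lambda\rho+(1-\lambda)^+(2\rho+\delta-x)^++\int_2^{2+x}\sum_{0\le i<h(y)}\big(2-v(y)-2i-\lambda\big)^+dy.$$

**Lemma 5.** *If $p>7n$ and $\lambda\ge0$, then $\operatorname{ord}_p\Delta_m\ge-n\Phi_\lambda(p/n)$.*

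**Proof.** Applying (4) $2n$ times to $F=RQ_1Q_2$, we obtain
$$L(F)=L(P(t-2n))+\sum_{s,j}A_{s,j}\big(\theta_s-T_s(j-2n)\big).$$
Thus the bilinear form $\mathcal L(Q_1Q_2)$ on polynomials of degree less than $m$ is the sum $\mathcal B_\infty+\sum_q\mathcal B_q$. Here $\mathcal B_\infty$ is the first term, and $\mathcal B_q$ collects the terms with $j\equiv q$. We estimate a minor $d$ of order $k$ of each form.

a) Call a pole $-j$ *far* if $j>2n+p$. For the other poles the numbers $T_s(j-2n)$ are $p$-integral, and each residue class contains at most one of these poles. Let $h_q$ be the sum of the orders of the far poles of $R$ with $j\equiv q$. Then $-v_q\le h_q+2$.

If $h_q=0$, the class contains at most one pole. Its coefficients $A_{s,j}$ are then $p$-integral for $Q_1,Q_2\in\mathbb Z[t]$, and so is $\mathcal B_q$.

Let $h_q\ge1$, and use the basis $(t+q)^i$. The far poles contribute a matrix of rank at most $h_q$, since their contribution depends only on $Q_1$ modulo a polynomial of degree $h_q$. By (7) and (8), its $(i,i')$ entry has valuation at least $v_q-2+i+i'$. The remaining pole contributes entries of valuation at least $v_q+1+i+i'$. Expand $d$ by linearity in the rows. At most $h_q$ rows of a nonzero term come from the first matrix, so
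$$\operatorname{ord}_pd\ge k(v_q-2)+k(k-1)+3(k-h_q)^+.$$
That is, $-\operatorname{ord}_pd$ is at most the sum over $i<k$ of the numbers $2-v_q-2i$ for $i<h_q$ and $-1-v_q-2i$ for $i\ge h_q$. The latter numbers are at most $1-h_q\le0$. Hence, for all $h_q\ge0$,
$$-\operatorname{ord}_pd\le\lambda k+\sum_{i<h_q}(2-v_q-2i-\lambda)^+.$$
By the Cauchy–Binet formula this also holds in the basis $t^i$.

b) The polynomial part of $Rt^{i+i'}$ has integer coefficients and degree at most $i+i'+\delta n$. By the von Staudt–Clausen theorem, $L(t^j)=\alpha B_j+\beta jB_{j-1}$ has valuation at least $-1$ and is $p$-integral for $j\le p-2$. Therefore the entries of $\mathcal B_\infty$ have valuation at least $-1$, and at most $(2r+\delta n-p)^+$ of its rows fail to be $p$-integral. Thus
$$-\operatorname{ord}_pd\le\lambda k+(1-\lambda)^+(2r+\delta n-p)^+.$$

The determinant $\Delta_m$ is a signed sum of products of minors, one from each form, whose orders add up to $m$. We add the above estimates, taking $2n<q\le2n+p$ as representatives. For $x=p/n$ we have $v(y)=v_q$ and $h(y)=h_q$ on $((q-1)/n,q/n]$, so the total is at most $n\Phi_\lambda(p/n)$. ∎

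The integrand in $\Phi_\lambda$ is a step function. Its jumps and the limits of integration have the form $z-kx$, where $z$ is one of the $b_i,c_i$. These numbers $z$ differ by at most 21, so for $x>7$ two such points can meet only when $2x\in\mathbb Z$. Hence $\Phi_\lambda$ is continuous and is linear between consecutive multiples of $\frac12$. Evaluation at these multiples gives the following table. In each row $\Phi_\lambda$ is linear between the listed points.

| $\ell$ | $\lambda$ | $x$ | $\Phi_\lambda(x)$ |
|---|---|---|---|
| 1 | 1 | 7, 7.5, 8, 9, 10, 10.5, 13 | 26, 24.5, 24, 25, 28, 28.5, 21 |
| 1 | 0 | 13, 15, 16, 17, 18, 20 | 21, 11, 7, 4, 2, 0 |
| 2 | 3 | 7, 7.5, 8.5, 9.5, 10, 10.5, 11 | 40, 38, 38, 42, 43, 42, 40 |
| 2 | 2 | 11, 12 | 40, 34 |
| 2 | 1 | 12, 12.5 | 34, 30 |
| 2 | 0 | 12.5, 13, 14, 15, 16, 17, 18 | 30, 25, 16, 9, 4, 1, 0 |

For example, let $\ell=2$, $\lambda=3$, $x=9$. Only the intervals $(4,5)$, $(5,6)$, $(6,8)$, $(8,9)$ contribute. On them $h=2$ and $v=-2,-3,-4,-3$ respectively, so $\Phi_3(9)=27+1+2+8+2=40$.

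Beyond the last listed point $\Phi_0$ vanishes. Let $\Phi$ be the function on $[7,\infty)$ given by the table. Then $\int_7^\infty\Phi(x)\,dx$ equals $203.25$ for $\ell=1$ and $269.75$ for $\ell=2$.

**Theorem 1.** *Let $C_1=328.7$ for $\ell=1$ and $C_1=575.2$ for $\ell=2$. If $n$ is large enough, $r-4\le m\le r$ and $\Delta_m\ne0$, then*
$$\log|\Delta_m|\ge\rho(\rho+\delta)n^2\log n-C_1n^2.$$

**Proof.** We have $\log|\Delta_m|=\sum_p\operatorname{ord}_p\Delta_m\cdot\log p$. Apply Lemma 3 for $p\le5\sqrt n$, Lemma 4 for $5\sqrt n<p\le7n$, and Lemma 5 for $p>7n$. The error terms of Lemma 3 add up to $o(n^2)$. Replacing $1/p$ by $1/(p-1)$ in Lemma 4 also costs $o(n^2)$.

We use the prime number theorem and its consequence
$$\sum_{p\le X}\frac{\log p}{p-1}=\log X-\gamma+o(1),$$
where $\gamma$ is Euler's constant. This gives the required inequality with $C_1$ replaced by
$$21\rho-\rho(\rho+\delta)(\log7-\gamma)+\frac14\int_0^7xW(x)\,dx+\int_7^\infty\Phi(x)\,dx+o(1).\tag{10}$$
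From $\int_1^\infty\varphi(y)y^{-3}dy=\gamma-\frac12$ we obtain, for $d>0$ and $k=\lfloor d/7\rfloor$,
$$\int_0^7x\varphi\Big(\frac dx\Big)dx=7(2k+1)d-\frac{49k(k+1)}2+d^2\Big(\log\frac d7+\gamma-\frac32-\sum_{i=1}^k\frac1i\Big).$$
Hence $\int_0^7xW(x)\,dx$ equals $19.17\ldots$ for $\ell=1$ and $21.94\ldots$ for $\ell=2$. Since $\log7-\gamma=1.368694\ldots$, the constant in (10) is less than
$$252-131.39+4.80+203.25<328.7\quad\text{and}\quad189+110.87+5.49+269.75<575.2,$$
respectively. ∎

## 4. Estimate of the determinants

Put $V(z)=\int\varepsilon(x)\log|z+x|\,dx$. For real $u$ we have
$$V(-u)=\sum_i\big((u-b_i)\log|u-b_i|-(u-c_i)\log|u-c_i|\big)-\delta.\tag{11}$$
We shall compare the weight $V(iy)-2\pi|y|$ with the potential of a superposition of arcsine distributions, in the manner of [13].

Define integers $\sigma_d$, $d\ge0$, by the condition $4-\varepsilon(x)-\varepsilon(-x)=\sum_{d<x}\sigma_d$ for nonintegral $x>0$. The nonzero ones are
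$$\begin{aligned}\ell=1:&\quad\sigma_0=-1,\quad\sigma_1=2,\quad\sigma_2=\dots=\sigma_5=1,\quad\sigma_{20}=-1;\\ \ell=2:&\quad\sigma_1=\dots=\sigma_6=1,\quad\sigma_{19}=\sigma_{20}=-1.\end{aligned}$$
For $s\ge0$ let
$$N(s)=\frac12\sum_d\sigma_d\Big(\sqrt{d^2+s^2}-d\Big)=\frac12\sum_d\sigma_d\int_d^\infty\Big(1-\frac x{\sqrt{x^2+s^2}}\Big)dx.$$
Its values, rounded upwards, are as follows.

| $s$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $\ell=1$ | 0.212 | 1.332 | 2.890 | 4.692 | 6.637 | 8.670 | 10.757 |
| $\ell=2$ | 0.534 | 1.824 | 3.546 | 5.527 | 7.669 | | |

Differentiation shows that $N'(s)\ge1$ for $s\ge5$. Let $s_0>5$ be the root of $N(s)=\rho$. Then $s_0\approx7.5880$ for $\ell=1$ and $s_0\approx5.5984$ for $\ell=2$.

The function $N$ is convex on $[0,s_0]$. Indeed, $2N''=\sum\sigma_dd^2(d^2+s^2)^{-3/2}$. The negative terms add up to at most $0.05$ and $0.11$ in absolute value in the two cases, and the positive terms exceed $0.07$ and $0.12$. Since $N'(0)\ge-\frac12$, convexity and the table give
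$$N(s)/s\ge-\tfrac12\ \text{ on }(0,1],\qquad N(s)>0\ \text{ on }[1,s_0],\qquad N(s)/s\ge\tfrac12\ \text{ on }[2,s_0].\tag{12}$$

Let $\nu_s$ be the arcsine distribution on the segment $[-is,is]$. Its potential is
$$\int\log|z-\xi|\,d\nu_s(\xi)=\log\frac{|z+\sqrt{z^2+s^2}|}2=\log\frac s2+G_s(z),$$
where $G_s(iy)=0$ for $|y|\le s$ and $G_s(iy)=\operatorname{arcosh}(|y|/s)$ otherwise. Define a signed measure of total mass $\rho$ and its potential by
$$\nu=\int_0^{s_0}\nu_s\,dN(s),\qquad U(z)=\int\log|z-\xi|\,d\nu(\xi).$$
The function $U$ is continuous by dominated convergence. Its gradient tends to zero at infinity, so it is uniformly continuous.

The integral of $\log|z-\xi|$ against $\nu_s\times\nu_{s'}$ equals $\log(\max(s,s')/2)$. Therefore $|\nu|$ has finite energy, and
$$\mathcal E=\int U\,d\nu=\rho^2\log\frac{s_0}2-\int_0^{s_0}N(s)^2\,\frac{ds}s.$$
In the last integral we replace $N$ by the broken line with nodes at the integers and at $s_0$. For $\ell=1$ and $s\le1$ we use $|N(s)|\le s/2$ instead. By convexity this gives upper bounds, and they are less than $49.3$ and $27.5$ respectively. The first term exceeds $192.01$ and $83.37$. Hence
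$$\mathcal E>142.71\quad(\ell=1),\qquad\mathcal E>55.87\quad(\ell=2).\tag{13}$$

Put $A=V(0)+2\int_0^{s_0}\log(s/2)\,dN(s)$. We have $V(0)=\sum\sigma_d(d\log d-d)$. Integrating by parts and writing $S_d=\sqrt{d^2+s_0^2}$, we get
$$A=2\rho\log\frac{s_0}2+\sum_d\sigma_d\Big(d\log\frac{d+S_d}2-S_d\Big)=\begin{cases}-20.205\ldots,&\ell=1,\\-61.814\ldots,&\ell=2.\end{cases}\tag{14}$$

**Lemma 6.** *For all real $y$ we have $2U(iy)+V(iy)-2\pi|y|\le A$. For $|y|\ge4s_0$ the left side is at most $A-|y|/2$.*

**Proof.** Since $\int_0^\infty\log(1+y^2/x^2)\,dx=\pi|y|$, we have
$$V(iy)-2\pi|y|=V(0)-\frac12\sum_d\sigma_d\int_d^\infty\log\Big(1+\frac{y^2}{x^2}\Big)dx.$$
Next,
$$\frac12\log\Big(1+\frac{y^2}{x^2}\Big)=\int_0^\infty G_s(iy)\frac{xs\,ds}{(x^2+s^2)^{3/2}},$$
because both sides vanish at $y=0$ and have derivative $y/(x^2+y^2)$. Consequently
$$V(iy)-2\pi|y|=V(0)-2\int_0^\infty G_s(iy)\,dN(s),$$
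and
$$2U(iy)+V(iy)-2\pi|y|=A-2\int_{s_0}^\infty G_s(iy)\,dN(s).$$
Both assertions follow, since here $N'\ge1$, $G_s\ge0$, and $G_s(iy)\ge1$ for $s\le|y|/2$. ∎

Let $\Gamma$ be the circle $|z|=22$ if $\ell=1$, and the segment $[-19,-6]$ if $\ell=2$. Put $C_2=97$ for $\ell=1$ and $C_2=109$ for $\ell=2$.

**Lemma 7.** *On $\Gamma$ we have $2U(z)+V(z)\le A+C_2$.*

**Proof.** For $u>0$, integration by parts gives
$$U(-u)=\rho\log\frac{u+\sqrt{u^2+s_0^2}}2-\int_0^{s_0}\frac{N(s)}s\Big(1-\frac u{\sqrt{u^2+s^2}}\Big)ds.$$
The factor in brackets increases with $s$, so the integral is nonnegative by (12). Thus
$$2U(-u)+V(-u)\le f(u):=V(-u)+2\rho\log\frac{u+\sqrt{u^2+s_0^2}}2.$$

a) Let $\ell=1$. The moments of $\nu$ are real, and the odd ones vanish. For $z=-22e^{i\vartheta}$ we therefore have
$$2U(z)+V(z)=20\log22+\sum_{k\ge1}\frac{f_k\cos k\vartheta}{k\,22^k},\qquad f_k=-\int\varepsilon(x)x^kdx-2\int\xi^kd\nu(\xi).$$
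We have $\varepsilon=-1$ on $(5,20]$. The positive part of $\varepsilon$ has integral 11 and is supported in $[-1,4]$. The total variation of $\nu$ is at most 13, by (12) and convexity. Hence $f_1\ge187.5-44>0$, and for $k\ge2$
$$f_k\ge\frac{19\cdot20^k}{k+1}-37\cdot7.6^k>0.$$
So the maximum on $\Gamma$ is attained at $z=-22$. By (11) and (14), $f(22)<76.45<A+97$.

b) Let $\ell=2$. On $(6,19)$ the derivative
$$f'(u)=\log\frac{(u+1)u^2(19-u)(20-u)}{(u-2)(u-3)(u-4)(u-5)(u-6)}+\frac{18}{\sqrt{u^2+s_0^2}}$$
is decreasing. We have $f'(15)>0$, $-0.05<f'(15.5)<0$ and $f(15.5)<47.1$. Hence $f(u)<47.13<A+109$ on $[6,19]$. ∎

**Lemma 8.** *If $r-4\le m\le r$, then for all $z_1,\dots,z_m\in\mathbb C$*
$$\sum_{i\ne j}\log|z_i-z_j|\le2n\sum_iU(z_i)-n^2\mathcal E+O\Big(\sum_i\log(2+|z_i|)\Big)+o(n^2).$$

**Proof.** We use the following fact [14, Lemma I.1.8]. If $\chi$ is the difference of two compactly supported positive measures of finite energy and equal mass, then $\iint\log|z-\xi|\,d\chi\,d\chi\le0$.

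Let $\chi_i$ be the uniform probability measure on the circle $|z-z_i|=1/n$, and take $\chi=\sum\chi_i-(m/\rho)\nu$. The integral of $\log|z-\xi|$ against $\chi_i\times\chi_j$ equals $-\log n$ for $i=j$. For $i\ne j$ it is at least $\log|z_i-z_j|$, by subharmonicity. Thus
$$\sum_{i\ne j}\log|z_i-z_j|\le\frac{2m}\rho\sum_i\int U\,d\chi_i-\frac{m^2}{\rho^2}\mathcal E+m\log n.$$
It remains to note that $m/\rho=n+O(1)$, that $U(z)=O(\log(2+|z|))$, and that $U$ is uniformly continuous. ∎

**Theorem 2.** *Let $C_3=385.1$ for $\ell=1$ and $C_3=612.1$ for $\ell=2$. If $n$ is large enough, $r-4\le m\le r$ and $|\Lambda|\le He^{-C_2n}$, then*
$$\log|\Delta_m|\le r\log H+\rho(\rho+\delta)n^2\log n-C_3n^2.$$

**Proof.** Let $Q$ be a polynomial of degree at most $2r-2$. For $\ell=2$ the function $RQ$ has degree at most $-2$, so that $K_1(RQ)=0$. In both cases (3) gives
$$\mathcal L(Q)=M(RQ)-\ell(\ell+1)\Lambda K_\ell(RQ).$$
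We write both terms as integrals in the variable $z$, where $t=nz-\frac12$.

After an integration by parts, $M(RQ)$ is the integral of $RQ$ over the line $z=iy$ against a kernel of size $O(nHe^{-2\pi n|y|})$. For $\ell=1$, the sum $K_1(RQ)$ is the integral of $RQ\,dt/2\pi i$ over the circle $z\in\Gamma$, which surrounds all the poles. For $\ell=2$,
$$K_2(RQ)=\sum_{6n<j\le19n}Q(-j)\cdot\big((t+j)^2R(t)\big)\big|_{t=-j},$$
and the corresponding points $z$ lie on the segment $\Gamma$.

We have $t+u=n\big(z+(u-\frac12)/n\big)$. Comparing sums with integrals on the intervals of monotonicity of $x\mapsto\log|z+x|$, we find that
$$|R(t)|\le n^{\delta n+O(1)}e^{nV(z)}$$
uniformly on the line and on the circle. The same bound holds for $|(t+j)^2R(t)|$ at a double pole $t=-j$.

Thus $\mathcal L(Q)=\int Q(nz-\frac12)\,d\mu(z)$, where $\mu$ is a complex measure on $i\mathbb R\cup\Gamma$ that does not depend on $Q$. By Lemmas 6 and 7 and the hypothesis on $\Lambda$, for every fixed $k$
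$$\int e^{2nU(z)}(2+|z|)^k\,d|\mu|(z)\le n^{\delta n+O(1)}e^{An}\big(H+|\Lambda|e^{C_2n}\big)\le Hn^{\delta n+O(1)}e^{An}.$$
Heine's formula for a Hankel determinant reads
$$\Delta_m=\frac{n^{m(m-1)}}{m!}\int\prod_{i<j}(z_i-z_j)^2\,d\mu(z_1)\cdots d\mu(z_m).$$
Applying Lemma 8 to the integrand, we obtain
$$\log|\Delta_m|\le m\log H+\rho(\rho+\delta)n^2\log n+(\rho A-\mathcal E+o(1))n^2.$$
By (13) and (14), $\rho A-\mathcal E<-385.11$ for $\ell=1$ and $\rho A-\mathcal E<-612.16$ for $\ell=2$. ∎

## 5. Linear independence measure

**Theorem 3.** *There is an effective constant $H_0$ such that both inequalities (1) hold for all integers $a_0,a_1,a_2$ with $H=\max|a_i|\ge H_0$.*

**Proof.** We may assume that $(a_1,a_2)\ne(0,0)$. Put $\kappa=56$ for $\ell=1$ and $\kappa=36.5$ for $\ell=2$, so that $\kappa<C_3-C_1$. Take $n=\lceil\rho\kappa^{-1}\log H\rceil$. Then $r\log H\le\kappa n^2$.

Choose $m$ by Lemma 2. If $H$ is large and $|\Lambda|\le He^{-C_2n}$, then Theorems 1 and 2 give $-C_1\le\kappa-C_3$, which is false. Hence
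$$|\Lambda|>He^{-C_2n}\ge e^{-C_2}H^{1-\rho C_2/\kappa}.$$
The number $\rho C_2/\kappa$ is less than $20.8$ for $\ell=1$ and less than $26.9$ for $\ell=2$. This proves (1). ∎

**Corollary 1.** *There is an effective constant $c>0$ such that, for all integers $p$ and $q\ge1$,*
$$\left|\frac{\zeta(3)}{\pi^2}-\frac pq\right|>\frac c{q^{21}},\qquad\left|\frac{\zeta(3)}{\pi^4}-\frac pq\right|>\frac c{q^{27}}.$$

**Proof.** We may assume that $|p|\le q$ and that $H_0$ is an integer. Apply Theorem 3 to the forms $H_0(q\zeta(3)-6p\zeta(2))$ and $H_0(q\zeta(3)-90p\zeta(4))$. ∎
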